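# The $3^\infty$-Selmer groups of Mordell curves and the density of sums of two rational cubes

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the distribution of $3^\infty$-Selmer groups in every cubic twist family $y^2=x^3+dn^2$, and in the family of all curves $y^2=x^3+k$ ordered by conductor. In each family half of the curves have Selmer corank 0 and half have corank 1. In particular, 100% have rank at most one, and at least half of all positive integers are not sums of two rational cubes. With the recently announced 3-converse theorem, it follows that exactly half of all positive integers are such sums. The main new tool is a strong cancellation estimate for Cassels–Tate pairings of arbitrary depth.

## 1. Introduction

Let $E_k$ be the curve $y^2=x^3+k$, and let $\phi:E_k\to E_{-27k}$ be the 3-isogeny with kernel $\{O,(0,\pm\sqrt k)\}$. One expects half of these curves to have rank 0 and half to have rank 1, and the same within each cubic twist family $k=dn^2$. The curve $x^3+y^3=n$ is isomorphic to $E_{-432n^2}$, so this predicts that half of the positive integers are sums of two rational cubes.

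### Previous results

Bhargava, Elkies and Shnidman [BES] computed the average size of $\mathrm{Sel}_\phi(E_k)$, with the curves ordered by $|k|$. They deduced that the average rank is less than 1.29, or 1.21 using work of Ruth. Kriz and Li [KL] found positive proportions of analytic rank 0 and 1.

Alpöge, Bhargava and Shnidman [ABS] proved that the 2-Selmer group has average size 3 in each cubic twist family. They deduced that at least $1/6$ of the positive integers are not sums of two rational cubes, and that at least $2/21$ are.

Koymans and Smith [KS] found the distribution of the 3-Selmer group in these families. They showed that at least 31.95% of the positive integers are not sums of two rational cubes and, given a 3-converse theorem, that at least 47.92% are. To my knowledge these are the best previous bounds.

For quadratic twists, Smith [Sm1, Sm2] proved that the $2^\infty$-Selmer corank is 0 or 1, each with density $1/2$. As explained in [KS], his estimates are too weak for cubic twists over $\mathbb Q$, because one of the two isogeny Selmer groups is almost always very large.

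### New results

Let $\mathcal F(X)$ be either of the families
$$\mathcal F_d(X)=\{dn^2:1\le n\le X\},\qquad \mathcal F_*(X)=\{k\text{ sixth-power-free}:\ \mathrm{cond}(E_k)\le X^2\},$$
where $d$ is any fixed nonzero integer. The second family lists all elliptic curves over $\mathbb Q$ with $j$-invariant 0.

Write the global Selmer ratio of [BES] as
$$3^{\nu(k)}=\prod_{v\le\infty}\frac{|E_{-27k}(\mathbb Q_v)/\phi E_k(\mathbb Q_v)|}{|E_k(\mathbb Q_v)[\phi]|}.\tag{1}$$
Put $E_k^\circ=E_k$ if $\nu(k)<0$, and $E_k^\circ=E_{-27k}$ otherwise. This choice of isogenous curve does not affect ranks or coranks. For $j\ge1$ put
$$r_j(k)=\dim_{\mathbb F_3}\big(3^{j-1}\mathrm{Sel}_{3^\infty}(E_k^\circ)\big)[3].$$
These numbers determine the group $\mathrm{Sel}_{3^\infty}(E_k^\circ)$.

Let $\pi(n\mid N)$ be the probability that a uniformly random alternating $N\times N$ matrix over $\mathbb F_3$ has kernel of dimension $n$. Put
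$$\pi(n)=\frac12\lim_{\substack{N\to\infty\\N\equiv n\ (2)}}\pi(n\mid N)=\frac12\,3^{-n(n-1)/2}\prod_{i\ge0}(1-3^{-2i-1})\prod_{i=1}^n(1-3^{-i})^{-1}.$$
This is a probability distribution, with mass $1/2$ on each parity.

**Theorem A.** *For either family, all $h\ge1$ and all $n_1\ge\dots\ge n_h\ge0$,*
$$\lim_{X\to\infty}\frac{\#\{k\in\mathcal F(X):r_j(k)=n_j\text{ for }1\le j\le h\}}{\#\mathcal F(X)}=\pi(n_1)\prod_{j=1}^{h-1}\pi(n_{j+1}\mid n_j).$$

This is the distribution of the model in [BKLPR]. The case $h=1$ for $\mathcal F_d$ is the theorem of [KS], which we do not use.

**Corollary B.** *In either family, $\mathrm{Sel}_{3^\infty}(E_k)$ has corank 0 for 50% of $k$ and corank 1 for 50% of $k$. Consequently:*

1. *100% of the curves have rank at most 1, and at least 50% have rank 0.*
2. *In every cubic twist family, the limsup of the average rank is at most $1/2$.*
3. *The positive integers that are not sums of two rational cubes have lower density at least $1/2$.*

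These results are unconditional. To produce rational points we need the following statement.

**(3-converse)** *If $E/\mathbb Q$ has $3^\infty$-Selmer corank $r\in\{0,1\}$, then its analytic and Mordell–Weil ranks equal $r$, and its Tate–Shafarevich group is finite.*

For CM curves and $r=0$ this is a theorem of Burungale and Tian [BT1]. The general statement is the case $p=3$ of Theorem 1.1 of the recent preprint [OA]; see [BT2] for an exposition. I have not verified that proof. It is used only for the next corollary.

**Corollary C.** *Granting the 3-converse, half of the curves in either family have analytic and Mordell–Weil rank 0, and half have analytic and Mordell–Weil rank 1. In particular, the positive integers that are sums of two rational cubes have density exactly $1/2$.*

The last assertion also follows from Corollary B if the 3-primary Tate–Shafarevich groups are finite. Our method does not treat the full family ordered by $|k|$, where a typical $k$ has too few square factors.

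### The method

Following Smith, we compare Cassels–Tate pairings across a combinatorial cube of twists, and we read their alternating sum from a Frobenius element. The difficulty is that the Selmer elements being paired exist only on a very thin set of twists. Koymans and Smith overcame this for the first pairing with a trilinear large sieve. Theorem 5.3 below treats every depth.

A cocycle is determined by its values on generators of a Galois group. Prescribed values define a function on *words* in the generators for every twist, whether or not they come from a cocycle. (This is Fox calculus, as in the theory of arithmetic Milnor invariants [Mo].) That function has low degree in the twisting primes. So the thin set is the zero set of a low-degree map, and its indicator function is an average of low-degree phases. Cauchy–Schwarz removes these phases and leaves a Chebotarev sum in a field of bounded degree.

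## 2. Primes and boxes

Fix the family and the numbers $h,n_1,\dots,n_h$. Implied constants and $o(1)$ terms depend only on these. Let $X$ be large, and put
$$\ell=\log\log X,\qquad z=\exp(\ell^{20}),\qquad \eta=\exp(-\ell^5).$$
Write $G=\mathrm{Gal}(\overline{\mathbb Q}/\mathbb Q)$, write $G_v$ for a decomposition group, and write $G(S)$ for the largest quotient of $G$ unramified outside $S$. Let $\omega(m)$ be the number of primes dividing $m$.

A *block* is the set of primes in an interval $(y,(1+\ell^{-2})y]$, where $y=z(1+\ell^{-2})^i\le X$ for an integer $i\ge0$. By the prime number theorem it has $\sim\ell^{-2}y/\log y$ elements.

Fix a constant $D\ge12$, large in terms of $h$. We use the following theorem of Lemke Oliver and Smith.

**Theorem 2.1** ([LS, §1.2]). *For each $\epsilon>0$ there are $c,C>0$ such that the following holds for all but $O_\epsilon(\Delta^\epsilon)$ Galois number fields $K\ne\mathbb Q$ of degree at most $D$ and absolute discriminant $\Delta_K\le\Delta$. Every faithful irreducible character $\chi$ of $\mathrm{Gal}(K/\mathbb Q)$ satisfies*
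$$\Big|\sum_{p\le y}\chi(p)\Big|\le\frac{y}{\log y}\exp(-c\sqrt{\log y})\qquad\text{for all }y\ge(\log\Delta_K)^C.$$
*Here $\chi(p)=\chi(\mathrm{Frob}_p)$ if $p$ is unramified, and $\chi(p)=0$ otherwise.*

**Lemma 2.2.** *One can choose a set $\mathcal Q=\mathcal Q_X$ of squarefree integers, decomposition groups $G_p$, and arithmetic Frobenius elements $\sigma_p\in G_p$, with the following properties.*

*(a) $\#\{Q\in\mathcal Q:Q\le Y\}\ll Y^{1/10}$ for all $Y\ge1$, and $\inf\mathcal Q\to\infty$ as $X\to\infty$.*

*(b) Call an integer $m$ **clean** if $\mathrm{rad}(m)\le X^3$ and no element of $\mathcal Q$ divides $m$. Let $L/\mathbb Q$ be Galois of degree at most $D$, with all ramified primes dividing a clean integer. Then for every block $\mathcal P$ and every $g\in\mathrm{Gal}(L/\mathbb Q)$,*
$$\Pr_{p\in\mathcal P}(\sigma_p|_L=g)=[L:\mathbb Q]^{-1}+O(\eta).$$

*Proof.* Let $Q(K)$ be the product of the primes ramified in $K$. For fields of degree at most $D$ we have $\Delta_K\le Q(K)^{O(1)}$. Let $\mathcal Q$ consist of the numbers $Q(K)\le X^3$ such that $K\ne\mathbb Q$ is Galois of degree at most $D$ and has a faithful irreducible character whose mean on some block exceeds $\eta$ in absolute value.

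Since $z$ exceeds every fixed power of $\log X$, such a field is an exception in Theorem 2.1. Taking $\epsilon$ small gives the count in (a). Any fixed field ceases to contribute for large $X$, by Chebotarev's theorem with the classical error term. Only finitely many fields have a given $Q(K)$, so $\inf\mathcal Q\to\infty$.

For $L$ as in (b), every nontrivial irreducible character is faithful for some subfield, and so has mean $O(\eta)$ on every block. The $O(\log X)$ ramified primes are negligible. Thus Frobenius *conjugacy classes* are equidistributed on every block, with error $O(\eta)$.

Now conjugate the pairs $(G_p,\sigma_p)$ by independent Haar-random elements of $G$. By Hoeffding's inequality, the proportion in (b) differs from its expectation by more than $\eta$ with probability at most $2\exp(-\eta^2z^{1/2})$. There are only $X^{O(1)}$ triples $(L,\mathcal P,g)$. Hence some choice works for all of them. ∎

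For each $p$ in a block, let $\kappa_p(g)=g(p^{1/3})/p^{1/3}\in\mu_3$. Put $\zeta=e^{2\pi i/3}$, and choose $\tau_p$ in the inertia subgroup of $G_p$ with $\kappa_p(\tau_p)=\zeta$. This element generates the maximal pro-3 quotient of inertia.

A *box* consists of an integer $k_0\ne0$, distinct blocks $\mathcal P_1,\dots,\mathcal P_s$ containing no prime factor of $k_0$, and exponents $e_1,\dots,e_s\in\{2,4\}$. Give $\mathcal B=\prod\mathcal P_i$ the uniform measure, and identify $x\in\mathcal B$ with
$$k(x)=k_0\prod_i x_i^{e_i}.$$
Put $F=\mathbb Q(\sqrt{k_0},\sqrt{-3})$. The box is *good* if:

- **(B1)** $s\ge\ell/2$ and $s+\omega(6k_0)\le10\ell$.
- **(B2)** At most $\ell^{1/4}$ primes $p\ge5$ have $v_p(k_0)$ even and positive, and $\dim\mathrm{Cl}(F)[3]\le\ell^{1/4}$.
- **(B3)** For independent $x,x^*\in\mathcal B$, the integer $6k_0\prod x_ix_i^*$ is clean with probability at least $1-z^{-1/4}$. In particular, $6k_0$ is clean.

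A *cell* of a box is a level set of $\prod x_i^{e_i}\bmod 9$. On a cell, the classes of $k(x)$ modulo sixth powers in $\mathbb Q_2$, $\mathbb Q_3$ and $\mathbb R$ are constant.

**Proposition 2.3.** *After removing a proportion $o(1)$ of its elements, $\mathcal F(X)$ is a disjoint union of cells of good boxes.*

*Proof.* Choose $k\in\mathcal F(X)$ uniformly. For $\mathcal F_d$, put $m=n$, where $k=dn^2$.

For $\mathcal F_*$, let $m$ be the product of the primes $p\ge5$ dividing $k$. The conductor is $2^a3^bm^2$, where $a,b$ are bounded and depend only on $k$ modulo sixth powers in $\mathbb Q_2$ and $\mathbb Q_3$. Each squarefree $m$ prime to 6 comes from $72\cdot5^{\omega(m)}$ sixth-power-free integers $k$. The sum of $5^{\omega(m)}$ over such $m\le Y$ is asymptotic to a constant times $Y(\log Y)^4$. Hence $\#\mathcal F_*(X)\asymp X(\log X)^4$.

In both families it follows that
$$\Pr(e\mid6k)\ll5^{\omega(e)}/e\qquad(e\text{ squarefree}).\tag{2}$$

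*Construction of the boxes.* By (2), two primes of one block divide $k$ with probability $\ll\sum_{\mathcal P}(\sum_{p\in\mathcal P}1/p)^2\ll1/\ell$. Discard these $k$. For $\mathcal F_d$, also discard those with $p^2\mid n$ for some $p>z$. For each remaining $k$, let the primes $p>z$ with $v_p(k)\in\{2,4\}$ vary in their blocks. This gives a box, and any two such boxes are equal or disjoint.

On a box, $m$ varies by a factor $1+O(s/\ell^2)$. So, given (B1), the cells not wholly contained in $\mathcal F(X)$ account for a proportion $o(1)$. It remains to show that the box of $k$ is good with probability $1-o(1)$.

*Condition (B1).* By (2), the expected number of primes $p\le z$ dividing $k$ is $O(\log\ell)$. For $\mathcal F_d$, (B1) now follows from the Hardy–Ramanujan theorem. For $\mathcal F_*$, use the standard bound
$$\sum_{m\le X}\mu^2(m)f(m)\ll\frac X{\log X}\prod_{p\le X}\Big(1+\frac{f(p)}p\Big)$$
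for nonnegative multiplicative $f$ bounded on primes. It gives $\mathbb E\,2^{\omega(k)}\ll e^{5\ell}$ and $\mathbb E\,2^{-s}\ll e^{-\ell}\log z$. Apply Markov's inequality.

*Condition (B2).* Only primes $p\le z$ divide $k_0$ to a positive even power, and their expected number is $O(\log\ell)$. For $\mathcal F_d$ the field $F$ is fixed.

For $\mathcal F_*$, let $h_3(\Delta)=|\mathrm{Cl}(\mathbb Q(\sqrt\Delta))[3]|$. Genus theory and [CKPS, Theorem 1.3] give
$$\sum_{|\Delta|\le Y}3^{\omega(\Delta)}h_3(\Delta)\ll Y(\log Y)^2,$$
the sum being over fundamental discriminants. Separating the primes of even exponent in $k$, we obtain
$$\sum_{k\in\mathcal F_*(X)}\big(h_3(k)+h_3(-3k)\big)\ll\sum_{m'\le X}2^{\omega(m')}\sum_{|\Delta|\le24X/m'}3^{\omega(\Delta)}h_3(\Delta)\ll X(\log X)^4.$$
Since $|\mathrm{Cl}(F)[3]|=h_3(k)h_3(-3k)$, Markov's inequality gives (B2).

*Condition (B3).* By (2) and Lemma 2.2(a), $6k$ is clean with probability $1-o(1)$. Also, (2) gives $\mathbb E\gcd(Q,6k)^{1/2}\ll Q^{1/20}$ for squarefree $Q$. Hence
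$$\sum_{Q\in\mathcal Q,\ Q>z}\big(\gcd(Q,6k)/Q\big)^{1/2}$$
has mean $O(z^{-7/20})$, and is at most $z^{-1/4}$ with probability $1-o(1)$.

Suppose $k$ has both properties. An element $Q\in\mathcal Q$ can divide $6k_0\prod x_ix_i^*$ only if $Q>z$. A block containing $p$ has more than $2\sqrt p$ elements, so $Q$ does so with probability at most $(\gcd(Q,6k_0)/Q)^{1/2}$. Summing over $Q$ gives (B3). ∎

From now on we fix a good box. All estimates are uniform in it. Replacing $k_0$ by $-27k_0$ gives another good box, its *mirror*, in which $\phi$ and its dual $\hat\phi$ exchange roles.

## 3. The isogeny descent

Put $E=E_{k_0}$, $E'=E_{-27k_0}$, $E_x=E_{k(x)}$ and $E'_x=E_{-27k(x)}$. Let $\zeta$ act on these curves by multiplying the first coordinate, and put $\lambda=\zeta-1$. The isogenies $\phi$ and $\hat\phi$ commute with $\zeta$. Their kernels are
$$M=E[\lambda],\qquad M'=E'[\lambda].$$
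The group $G$ acts on these through the characters of $\mathbb Q(\sqrt{k_0})$ and $\mathbb Q(\sqrt{-3k_0})$.

Scaling coordinates identifies $E_x$ with $E$, and $E'_x$ with $E'$, over $\overline{\mathbb Q}$. These identifications respect $\zeta$, $\phi$, $\hat\phi$ and the Weil pairing $\langle\ ,\ \rangle:M'\times M\to\mu_3$. If $\rho$ denotes the Galois action on $E$ or $E'$, the action on the twist becomes
$$\rho_x(g)=\kappa_x(g)\rho(g),\qquad\kappa_x=\prod_i\kappa_{x_i}^{e_i}.\tag{3}$$
Thus the Galois modules $M,M'$ do not depend on $x$, and $\tau_{x_i}$ acts on 3-power torsion as $\zeta^{e_i}\ne1$. We write $\partial P$ for the cocycle $g\mapsto\rho_x(g)P-P$.

Let $S_0$ be the set of places dividing $6k_0\infty$, and let $S_x=S_0\cup\{x_1,\dots,x_s\}$. Put
$$J=\{i:\sigma_{x_i}\text{ fixes }M\},\qquad J'=\{i:\sigma_{x_i}\text{ fixes }M'\},$$
where "fixes" means pointwise. For $u\in H^1(\mathbb Q,M)$, put $\mathrm{ev}(u)=(u(\tau_{x_i}))_i\in M^s$.

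**Lemma 3.1.** *Let $p=x_i$, and let $\mathcal L\subset H^1(\mathbb Q_p,M)$ be the image of the Kummer map $\delta$ on $E'_x(\mathbb Q_p)$.*

*(a) The map $\delta$ is an isomorphism $M'^{G_p}\to\mathcal L$. In particular, $\mathcal L=0$ unless $i\in J'$. Every nonzero class in $\mathcal L$ is ramified.*

*(b) If $i\in J\cap J'$, a nonzero class in $\mathcal L$ is a character cutting out $\mathbb Q_p(\sqrt[3]{4k(x)})$.*

*The same holds with primed and unprimed objects exchanged.*

*Proof.* Since $p\ne3$, the group $E'_x(\mathbb Q_p)/\phi E_x(\mathbb Q_p)$ is generated by 3-power torsion. That torsion is fixed by $\tau_p$, so it equals $M'^{G_p}$. A nonzero point of it is $\phi P$ with $P\in E_x[3]\setminus M$, and $\partial P(\tau_p)=(\zeta^{e_i}-1)P\ne0$. This proves (a). The point $P$ has coordinates $(\sqrt[3]{-4k(x)},\pm\sqrt{-3k(x)})$, which gives (b). ∎

**Lemma 3.2.** *On each cell, $\nu(k(x))-(|J'|-|J|)$ is a constant of size $O(\ell^{1/4})$. Each cell has measure $1/3+o(1)$, and each parity of $\nu$ occupies a proportion $1/2+o(1)$ of it.*

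*Proof.* By Lemma 3.1, the primes $x_i$ contribute $3^{|J'|-|J|}$ to (1). By [BES, §4], every local factor lies between $1/3$ and $9$. The factor at $p\ge5$ depends only on $v_p(k)$ and the square class of $k$, and it is 1 unless $v_p(k)$ is even and positive. The factors at $2,3,\infty$ are constant on a cell. With (B2), this proves the first claim.

The parity of $|J'|-|J|$ is that of $\#\{i:x_i\equiv2\bmod3\}$. Now $x_1$ is asymptotically uniform in $(\mathbb Z/9)^\times=\{\pm1\}\times\{1,4,7\}$. With the other coordinates fixed, its first component determines this parity and its second determines the cell. ∎

Call $x$ *positive* if
$$|J'|-|J|\ge\ell^{1/3},\qquad|J|\ge s/3,\qquad\text{and either }M'^G=M'\text{ or }|J'|\le2s/3.$$
Call $x$ *regular* if it is positive, $\mathrm{Sel}_{\hat\phi}(E'_x)=0$, and $\mathrm{ev}$ is injective on $\mathrm{Sel}_\phi(E_x)$.

**Proposition 3.3.** *With probability $1-o(1)$, the point $x$ is positive for exactly one of the box and its mirror. The probability that $x$ is positive but not regular is $o(1)$.*

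For fixed $d$, the vanishing of one isogeny Selmer group is known from [Ch] and [KS]. We need it uniformly in $k_0$.

*Proof.* By Lemma 2.2, the elements $\sigma_{x_i}|_F$ are independent and uniform up to $O(\eta)$. The variable $1_{i\in J'}-1_{i\in J}$ is a nonconstant function of $\sigma_{x_i}|_F$. Since $\ell^{1/3}=o(\sqrt s)$, the first claim follows from the central limit theorem and the law of large numbers.

For the second claim, condition on values of all the $\sigma_{x_i}|_F$ for which $x$ is positive. The coordinates remain independent, and $J,J'$ are now fixed. We need two facts about $N\in\{M,M'\}$.

First,
$$|H^1(G(S_0),N)|=3^{O(\ell^{1/4})}.\tag{4}$$
Indeed, if $p\ge5$ and $v_p(k_0)$ is odd, then inertia at $p$ acts nontrivially on $N$, and its first cohomology vanishes. Each other prime of $S_0$ contributes a bounded factor. The everywhere unramified classes inject into $\mathrm{Hom}(\mathrm{Cl}(F),N)$. Now use (B2).

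Second, fix a nonzero $u\in H^1(\mathbb Q,N)$ unramified outside a clean multiple of $6k_0$. If $i$ is an index at which Frobenius acts trivially on $N$, then
$$\Pr(u(\sigma_{x_i})=0)=\tfrac13+O(\eta).\tag{5}$$
Indeed, $u$ restricts to a nonzero homomorphism on $\mathrm{Gal}(\overline{\mathbb Q}/F)$, so it is equidistributed on each coset of that group. Apply Lemma 2.2 to the resulting field, which has degree at most 12.

A class in $\mathrm{Sel}_\phi(E_x)\cap\ker(\mathrm{ev})$ lies in $H^1(G(S_0),M)$. By Lemma 3.1(a), it vanishes at $\sigma_{x_i}$ for all $i\in J$. By (4) and (5), the expected number of nonzero such classes is at most $3^{O(\ell^{1/4})-s/3}=o(1)$.

Next we bound the expected number of nonzero $u\in\mathrm{Sel}_{\hat\phi}(E'_x)$. By (B3), we need only count points $x$ with $6k(x)$ clean. The set $R$ of indices where $u$ ramifies is contained in $J$. Fix $R$ and $(x_i)_{i\in R}$, with $6k_0\prod_{i\in R}x_i$ clean. By (4), there are at most $2^{|R|}3^{O(\ell^{1/4})}$ candidates for $u$. Fix one, and choose $i_0\in J'\setminus J$. If $u$ is a Selmer class, two conditions hold.

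- For each $i\in J'\setminus(R\cup\{i_0\})$ we have $u(\sigma_{x_i})=0$. By (5), this has probability $\ll3^{-|J'\setminus R|}$.
- For each $i\in R\cap J'$, Lemma 3.1(b) prescribes $x_{i_0}$ modulo cubes in $\mathbb F_{x_i}^\times$, once all other coordinates are fixed. These $x_i$ are $1\bmod3$. Expanding in cubic Dirichlet characters and applying Lemma 2.2, we see that this has probability $3^{-|R\cap J'|}+O(\eta)$.

Thus $u$ is a Selmer class with probability $\ll3^{-|J'|}$. Since $\sum_{R\subset J}2^{|R|}=3^{|J|}$, the expectation is at most $3^{|J|-|J'|+O(\ell^{1/4})}=o(1)$. ∎

## 4. Cassels–Tate pairings

Put
$$\mathcal S=\mathrm{Sel}_{3^\infty}(E_x),\qquad\mathcal S'=\mathrm{Sel}_{3^\infty}(E'_x),\qquad V_j=(3^j\mathcal S)[3]\quad(j\ge0).$$
By Cassels [Ca], the Cassels–Tate pairing $\mathrm{CT}$ on each of $\mathcal S,\mathcal S'$ is alternating, and its kernel is the maximal divisible subgroup. The maps $\phi$ and $\hat\phi$ are adjoint for these pairings.

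The annihilator of $\mathcal S[3^i]$ is therefore $3^i\mathcal S$. It follows that
$$(3^ja,w)\longmapsto\mathrm{CT}(a,w)\tag{6}$$
is a well-defined alternating form on $V_j$, with kernel $V_{j+1}$.

**Lemma 4.1.** *Let $x$ be regular. Then $r_j(k(x))=\dim V_j$ for $j\ge1$. Moreover,*
$$V_0=\mathcal S[\phi]=\mathrm{Sel}_\phi(E_x)/\delta(M'^G),\qquad\dim V_0=\nu(k(x))-2\dim M'^G.$$

*Proof.* By Lemma 3.2 we have $\nu>0$, so $E^\circ_{k(x)}=E'_x$. The kernel of $\hat\phi:\mathcal S'\to\mathcal S$ is the image of $\mathrm{Sel}_{\hat\phi}(E'_x)$, so it is zero. Both isogenies are surjective on maximal divisible subgroups. Thus $\hat\phi$ is also injective on the finite quotients by these subgroups, and its adjoint $\phi$ is surjective on them. Hence $\mathcal S'=\phi\mathcal S\cong\hat\phi\phi\mathcal S=3\mathcal S$, which gives the first claim.

Injectivity of $\hat\phi$ also gives $\mathcal S[3]=\mathcal S[\phi]$. This group is the quotient of $\mathrm{Sel}_\phi(E_x)$ by the image of $E'_x(\mathbb Q)[3^\infty]=M'^G$, on which $\delta$ is injective by Lemma 3.1. Finally, Cassels' formula [Ca] reads
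$$3^\nu=\frac{|M'^G|\,|\mathrm{Sel}_\phi(E_x)|}{|M^G|\,|\mathrm{Sel}_{\hat\phi}(E'_x)|},$$
and $M^G=0$ because $|J|<s$. ∎

Fix $j$ with $0\le j<h$, and put
$$t=2j+3,\qquad B=E'[3^{j+1}]=E'[\lambda^{t-1}].$$
Let $Z_x$ be the group of continuous cocycles $G(S_x)\to B$ for the action $\rho_x$.

Call $c\in Z_x$ *admissible* if $\hat\phi c$ defines an element of $\mathcal S$. Equivalently, for every place $v$ there is $P_v\in E'_x(\overline{\mathbb Q}_v)$ such that $c-\partial P_v$ takes values in $M'$ on $G_v$.

*This is a condition only at the places of $S_0$.* For $v\notin S_x$, the cocycle $c$ is unramified and the reduction is good, so $c=\partial P_v$ on $G_v$ for some $P_v$. For $p=x_i$, choose any $P_p\in E'[3^{j+2}]$ with
$$(\zeta^{e_i}-1)P_p=c(\tau_p).\tag{7}$$
Then $c-\partial P_p$ vanishes on inertia. On $G_p$ it therefore takes values in the inertia invariants, which are $M'$.

For admissible $c$, the cocycle $\bar c=3^j\hat\phi c$ takes values in $M$ and defines a class in $\mathrm{Sel}_\phi(E_x)$. For any $x$, regular or not, and admissible $c,c'$, put
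$$[c,c']_x=\mathrm{CT}(\hat\phi c,\bar c')=3^j\,\mathrm{CT}(\hat\phi c,\hat\phi c')\in\tfrac13\mathbb Z/\mathbb Z.$$
This pairing is bilinear and alternating. Up to a universal sign,
$$[c,c']_x=\sum_{v\in S_x}\mathrm{inv}_v\big((c-\partial P_v)\cup\bar c'\big).\tag{8}$$
This is the Weil-pairing definition of $\mathrm{CT}$ ([Mi, I.6.9], [PS, §12.2]). The global 2-cochain in that definition can be taken to be zero, because $\bar c'$ takes values in $M$ and $\hat\phi c$ lifts through $\hat\phi$ to the global cocycle $c$.

Write $\mathbf e(u)=e^{2\pi iu}$. For $p=x_i$, the value of $\mathbf e$ on the term of (8) at $p$ is
$$\big\langle c(\sigma_p)-(\rho_x(\sigma_p)-1)P_p,\ \bar c'(\tau_p)\big\rangle^{\pm1},\tag{9}$$
again with a universal sign. To see this, note that both expressions are trivial if $\bar c'$ is unramified at $p$. Otherwise Lemma 3.1(a) gives $M'\cong\mathbb Z/3$ and $M\cong\mu_3$ over $\mathbb Q_p$. Then (9) is the standard formula $\mathrm{inv}_p(\chi\cup a)=\pm v_p(a)\chi(\mathrm{Frob})$ for an unramified character $\chi$ with values in $\frac13\mathbb Z/\mathbb Z$.

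**Lemma 4.2.** *If $x$ is regular, then $c\mapsto\bar c$ maps the admissible cocycles onto the preimage $\widetilde V_j$ of $V_j$ in $\mathrm{Sel}_\phi(E_x)$. The pairing $[\ ,\ ]_x$ is the pullback of (6).*

*Proof.* Only surjectivity needs proof. Let $a\in\mathcal S$ with $3^ja\in V_j$. By Lemma 4.1, $3^j\phi a=0$. Hence $a$ comes from a Selmer class in $H^1(G(S_x),A)$, where $A=\ker(3^j\phi)=\hat\phi B$.

This class is locally of the form $\partial P$, so it lifts to $B$ at every place. The obstruction to a global lift thus lies in
$$\ker\Big(H^2(G(S_x),M')\to\prod_{v\in S_x}H^2(\mathbb Q_v,M')\Big).$$
By Poitou–Tate duality [Mi, I.4.10], this group is dual to the group of classes in $H^1(G(S_x),M)$ that are trivial at all $v\in S_x$. Such classes lie in $\mathrm{Sel}_\phi(E_x)\cap\ker(\mathrm{ev})=0$. So the lift exists, and the admissible cocycles map onto $V_j$.

Finally, let $T\in M'^G$ and choose $P$ with $3^{j+1}P=T$. Then $c=\partial P$ is admissible and $\bar c$ represents $\delta T$. ∎

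## 5. The main estimate

Let $\mathcal G$ be the Galois group over $\mathbb Q$ of the maximal pro-3 extension of $F$. Let $\mathcal G(S)$ be its largest quotient unramified outside $S$. The absolute Galois group of $F$ acts on 3-power torsion through the pro-3 group $1+\lambda\mathbb Z_3[\zeta]$. So our actions on torsion, the $\kappa_p$, and the cocycles in $Z_x$ all factor through $\mathcal G$.

By Kummer theory, $\mathcal G(S_0)$ has $O(|S_0|+\dim\mathrm{Cl}(F)[3])$ topological generators, and the image of each $G_v$ in $\mathcal G$ has $O(1)$. Fix a set $\Sigma\subset G$ of size $O(\ell)$, independent of $j$, such that:

- $\Sigma$ generates $\mathcal G(S_0)$;
- for each $v\in S_0$, the set $\Sigma\cap G_v$ generates the image of $G_v$ in $\mathcal G$.

**Lemma 5.1.** *If $S_0\subset S\subset S_0\cup\bigcup\mathcal P_i$, then $\Sigma$ and the $\tau_p$ with $p\in S\setminus S_0$ topologically generate $\mathcal G(S)$.*

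*Proof.* Let $\Pi\subset\mathcal G(S)$ be the pro-3 subgroup fixing $F$. The $\tau_p$ lie in $\Pi$ and normally generate the kernel of $\mathcal G(S)\to\mathcal G(S_0)$. Conjugation on the Frattini quotient of $\Pi$ factors through $\mathrm{Gal}(F/\mathbb Q)$, which $\Sigma$ generates. So the given elements generate $\mathcal G(S)$ modulo the Frattini subgroup of $\Pi$. They therefore generate $\mathcal G(S)$. ∎

Define the *type* of $c\in Z_x$ to be
$$\theta=\big((c(g))_{g\in\Sigma},\ (c(\tau_{x_i}))_{i\le s}\big)\in\Theta:=B^\Sigma\times B^s.$$
We write its coordinates as $\theta_g$ and $\theta_i$. By Lemma 5.1, taking types embeds $Z_x$ in $\Theta$. Let $\Theta_x$ be the image, and for $\theta\in\Theta_x$ let $c_x^\theta$ be the cocycle of type $\theta$. The group $\Theta$ does not depend on $x$, and it has order $3^{O(\ell)}$.

Choose a finite quotient $\Gamma$ of $\mathcal G(S_0\cup\bigcup\mathcal P_i)$ through which the following all factor: the action $\rho$ on $B$, the $\kappa_p$ for $p\in\bigcup\mathcal P_i$, and all cocycles in all the $Z_x$. Consider words in the alphabet $\Sigma\sqcup\{\tau_p:p\in\bigcup\mathcal P_i\}$. By Lemma 5.1 they represent every element of $\Gamma$. For each $p\in\bigcup\mathcal P_i$, fix a word $\mathbf s_p$ representing $\sigma_p$.

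For *any* $\theta\in\Theta$ and $x\in\mathcal B$, assign values to the letters by
$$\theta_x(g)=\theta_g\ \ (g\in\Sigma),\qquad\theta_x(\tau_{x_i})=\theta_i,\qquad\theta_x(\tau_p)=0\ \ (p\notin S_x).$$
For a word $\mathbf g=g_1\cdots g_n$, put
$$C_x^\theta(\mathbf g)=\sum_{l=1}^n\rho_x(g_1\cdots g_{l-1})\,\theta_x(g_l)\in B.\tag{10}$$

Let $I\subset\{1,\dots,s\}$, and let $x^0,x^1\in\mathcal B$ agree outside $I$. For $\epsilon\in\{0,1\}^I$, let $x^\epsilon$ have coordinate $x_i^{\epsilon_i}$ at each $i\in I$, and the common coordinates elsewhere. For a function $f$ from $\mathcal B$ to an abelian group, put
$$\Delta_If(x^0,x^1)=\sum_\epsilon(-1)^{|\epsilon|}f(x^\epsilon).$$
We say that $f$ has *degree $<t$* if $\Delta_If=0$ whenever $|I|=t$.

Call a subset of $\mathcal B$ *closed* if it is the common zero set of some functions of degree $<t$ with values in finite abelian groups. Since $\mathcal B$ is finite, a closed set is the zero set of a single such function. Intersections of closed sets are closed.

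**Lemma 5.2.** *Let $\theta\in\Theta$.*

*(a) For each word $\mathbf g$, the function $x\mapsto C_x^\theta(\mathbf g)$ has degree $<t$.*

*(b) If $\theta\in\Theta_x$ and $\mathbf g$ represents $g$, then $C_x^\theta(\mathbf g)=c_x^\theta(g)$.*

*(c) The set $\{x:\theta\in\Theta_x\}$ is closed.*

*Proof.* By (3), each term of (10) has the form
$$\Big(\prod_i\kappa_{x_i}(g)^{e_i}\Big)\,\rho(g)\theta_x(g_l).$$
The element $\theta_x(g_l)$ depends on at most one coordinate of $x$. Taking a difference in any other coordinate replaces one factor by a difference of cube roots of unity, which is divisible by $\lambda$. So $t$ differences give a multiple of $\lambda^{t-1}$, and $\lambda^{t-1}B=0$. This proves (a).

Part (b) is the cocycle identity.

For (c), it suffices by (a) to show that $\theta\in\Theta_x$ if and only if $C_x^\theta(\mathbf g)=0$ for all words representing $1\in\Gamma$. Necessity follows from (b). Conversely, $\mathbf g\mapsto(C_x^\theta(\mathbf g),\rho_x(\mathbf g))$ is a monoid homomorphism to the group $B\rtimes\mathrm{Aut}(B)$. If it kills all words representing 1, it factors through $\Gamma$. It also kills $\tau_p$ for $p\notin S_x$. Its first component is then a cocycle in $Z_x$ of type $\theta$. ∎

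**Theorem 5.3.** *Let $I=\{a,b,q_1,\dots,q_{t-2}\}$ be a set of $t$ indices. Suppose that:*

- *$\theta\in\Theta$ satisfies $\theta_a\notin\lambda B$ and $\theta_{q_1}\in\lambda B$;*
- *$\psi$ is a character of $B$ that is nontrivial on $M'$;*
- *$Y\subset\mathcal B$ is closed, and $\theta\in\Theta_x$ for all $x\in Y$;*
- *$\alpha$ is a function from $\mathcal B$ to the unit circle whose multiplicative difference $\Delta_I\alpha$ is identically 1.*

*Then*
$$\Big|\mathbb E_{x\in\mathcal B}\,1_Y(x)\,\alpha(x)\,\psi\big(c_x^\theta(\sigma_{x_b})\big)\Big|\ll\eta^{1/2^{t+1}}.$$

*Proof.* Put $f_0(x)=\alpha(x)\psi(C_x^\theta(\mathbf s_{x_b}))$, which is defined on all of $\mathcal B$, and put $f=1_Yf_0$. We must bound $\mathbb Ef$.

*Step 1: Cauchy–Schwarz.* Write $Y$ as the zero set of a function $R$ of degree $<t$. Then $1_Y=\mathbb E_\xi\,\xi(R)$, where $\xi$ runs over the characters of the target of $R$. Write $x=(y,p)$ with $p=x_b$. We have
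$$|\mathbb Ef|^2\le\mathbb E_y|\mathbb E_pf(y,p)|^2=\mathbb E_{\xi,p^*}\,\mathbb E_{y,p}\ \xi(R(y,p))\,f_0(y,p)\,\overline{f(y,p^*)}.\tag{11}$$

For a complex function $H$ on $\prod_{i\in I}\mathcal P_i$, repeated use of Cauchy–Schwarz gives the standard box-norm inequality
$$|\mathbb EH|^{2^t}\le\mathbb E_{x^0,x^1}\prod_{\epsilon\in\{0,1\}^I}\mathcal C^{|\epsilon|}H(x^\epsilon),$$
where $\mathcal C$ is complex conjugation. Apply this to the summand in (11), holding fixed $\xi$, $p^*$ and the coordinates outside $I$. Then average over these variables, using Jensen's inequality.

In the product over the cube, the factors $\xi(R)$ and $\alpha$ contribute 1. From here on let $\epsilon$ range over $\{0,1\}^{I\setminus\{b\}}$. The factor $\overline{f(y,p^*)}$ does not depend on $p$, so it contributes $\prod_\epsilon1_Y(y^\epsilon,p^*)$.

By Lemma 5.2(a), for each word $\mathbf g$ the sum
$$\Phi(\mathbf g)=\sum_\epsilon(-1)^{|\epsilon|}C^\theta_{(y^\epsilon,p)}(\mathbf g)\tag{12}$$
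is independent of $p\in\mathcal P_b$. So the remaining factor contributes $\psi(\Phi(\mathbf s_{p^0}))\overline{\psi(\Phi(\mathbf s_{p^1}))}$. We obtain
$$|\mathbb Ef|^{2^{t+1}}\le\mathbb E_{y^0,y^1,p^*}\Big[\prod_\epsilon1_Y(y^\epsilon,p^*)\cdot\big|\mathbb E_{p\in\mathcal P_b}\psi(\Phi(\mathbf s_p))\big|^2\Big],\tag{13}$$
where $y^0$ and $y^1$ agree outside $I$.

By (B3), at a cost of $O(z^{-1/4})$ we may restrict to triples $(y^0,y^1,p^*)$ with two properties. The first is that $y_i^0\ne y_i^1$ for all $i\in I\setminus\{b\}$. The second is that the product of $6k_0$ with all the primes of the triple is clean. Fix such a triple for which every $(y^\epsilon,p^*)$ lies in $Y$. It suffices to show that the inner mean in (13) is $O(\eta)$.

*Step 2: a governing field.* The cocycles $c_\epsilon=c^\theta_{(y^\epsilon,p^*)}$ all exist. Taking $p=p^*$ in (12) shows that $\Phi$ comes from a function on $G$:
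$$\Phi(g)=\sum_\epsilon(-1)^{|\epsilon|}c_\epsilon(g).$$
Each $c_\epsilon$ gives an affine action of $G$ on $B$, namely
$$A_\epsilon(g):w\mapsto\rho_{(y^\epsilon,p^*)}(g)w+c_\epsilon(g).$$
Let $L$ be the fixed field of the common kernel of these actions. Then $\Phi$ factors through $\mathrm{Gal}(L/\mathbb Q)$. The degree of $L$ is at most $|B\rtimes\mathrm{Aut}(B)|^{2^{t-1}}\le D$, and its ramified primes divide a clean integer. By Lemma 2.2, it remains to show that $\psi\circ\Phi$ has mean zero on $\mathrm{Gal}(L/\mathbb Q)$.

*Step 3: a commutator.* Write $\tau(i)=\tau_{y_i^0}$, and put
$$\gamma=[\tau(q_{t-2}),[\dots,[\tau(q_1),\tau(a)]\dots]].$$
If $\epsilon_i=1$, then $A_\epsilon$ is unramified at $y_i^0$. Hence $A_\epsilon(\gamma)=1$ for every $\epsilon\ne0$.

For $\epsilon=0$, the element $\tau(i)$ acts by $w\mapsto\zeta^{e_i}w+\theta_i$. So $[\tau(q_1),\tau(a)]$ acts as translation by
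$$(\zeta^{e_{q_1}}-1)\theta_a-(\zeta^{e_a}-1)\theta_{q_1}\in\lambda B\setminus\lambda^2B.$$
Each further commutator multiplies this vector by $\zeta^{\pm1}-1$. Thus $A_0(\gamma)$ is translation by a nonzero element $w_0$ of $\lambda^{t-2}B=M'$.

It follows that $\Phi(\gamma g)=\Phi(g)+w_0$ for all $g$. Since $\psi(w_0)\ne1$, the mean of $\psi\circ\Phi$ is zero. ∎

## 6. Equidistribution of the pairings

Partition $\mathcal B$ into *atoms of level $j$* according to the following data:

1. the cell of $x$, the values $\kappa_x(g)$ for $g\in\Sigma$, and, for each $i$, the value $\kappa_x(\sigma_{x_i})$ and the action of $\rho(\sigma_{x_i})$ on $E'[3^{j+2}]$;
2. the subgroup $\Theta_x\subset\Theta$.

A group of order $3^n$ has at most $3^{n^2}$ subgroups, so there are $\exp(O(\ell^2))$ atoms.

The data in item 1 determine $J$ and $J'$, so positivity is constant on an atom. Also, the atoms of level $j$ refine those of each level $j'<j$. Indeed, a cocycle takes values in $E'[3^{j'+1}]$ exactly when all coordinates of its type do.

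Fix an atom $\mathcal A$, and let $H$ be the value of $\Theta_x$ on it.

**Lemma 6.1.** *The function $1_{\mathcal A}$ is an integer combination of functions $1_Y$, where each $Y$ is closed and $H\subset\Theta_x$ for all $x\in Y$. The absolute values of the coefficients sum to at most $\exp(O(\ell^3))$.*

*Proof.* Each datum in item 1 is either a function of one coordinate, or a product in an abelian group of functions of at most two coordinates. Since $t\ge3$, prescribing these data defines a closed set. By Lemma 5.2(c), it remains closed after we impose $\Theta_x\supset H'$ for any subgroup $H'$.

Apply Möbius inversion over the subgroups $H'\supset H$. The sum of the absolute values of the coefficients is at most the number of chains of subgroups of $\Theta$, which is $\exp(O(\ell^3))$. ∎

For $v\in S_0$ and $\theta\in H$, the restrictions of $\kappa_x$ and $c_x^\theta$ to $G_v$ are determined by their values on $\Sigma$. So they do not depend on $x\in\mathcal A$. By (3), neither does the $G_v$-module $E'_x(\overline{\mathbb Q}_v)$. We conclude:

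> $(*)$ On $\mathcal A$, the admissibility of a cocycle depends only on its type. The terms of (8) at places of $S_0$ depend only on the two types.

For $\theta\in\Theta$, put $\bar\theta=(3^j\hat\phi\theta_i)_i\in M^s$. The kernel of $3^j\hat\phi$ on $B$ is $\lambda B$, so
$$\bar\theta_i=0\iff\theta_i\in\lambda B.\tag{14}$$
Let $W\subset M^s$ be the image of the admissible types in $H$.

For regular $x\in\mathcal A$, Lemma 4.2 shows that $\mathrm{ev}$ identifies $\widetilde V_j$ with $W$. Hence $\dim V_j$ is constant on the regular points of $\mathcal A$. By refinement, so is $\dim V_{j'}$ for each $j'\le j$.

**Proposition 6.2.** *Suppose that $\mathcal A$ contains a regular point, at which $\dim V_j=N$. If $j\ge1$, suppose that $N=n_j$. Then there is an $N$-dimensional $\mathbb F_3$-space $U$, and for every $x\in\mathcal A$ an alternating form $\Omega_x:U\times U\to\frac13\mathbb Z/\mathbb Z$, such that:*

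*(a) $\dim\ker\Omega_x=r_{j+1}(k(x))$ whenever $x$ is regular;*

*(b) for every alternating form $\Omega$ on $U$,*
$$\Pr(x\in\mathcal A,\ \Omega_x=\Omega)=3^{-N(N-1)/2}\Pr(\mathcal A)+O(\exp(-\ell^4)).$$

*Proof.* We first choose distinct indices $q_1,\dots,q_{t-2}$, and a subspace $U\subset W$ on which those coordinates vanish.

If $M'^G=0$, choose the $q_l$ outside $J'$. This is possible by positivity. By Lemma 3.1(a), we may take $U=W$.

If $M'^G=M'$, choose $t-2$ indices whose coordinate functions agree on $W$. For $j=0$ only one index is needed. For $j\ge1$ the pigeonhole principle applies, since $\dim W=n_j+1$ is bounded and $s\to\infty$. Let $U$ be the kernel of this common function. By Lemma 3.1(a), the line $\mathrm{ev}(\delta M')$ is nonzero in every coordinate, so $U$ is a complement to it.

In both cases, $U$ maps isomorphically onto $V_j$ at every regular point of $\mathcal A$.

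Lift a basis of $U$ to admissible types, and let $\Lambda\subset H$ be the group they generate. Then $\Lambda/3\Lambda\cong U$. So $(\theta,\theta')\mapsto[c_x^\theta,c_x^{\theta'}]_x$ induces an alternating form $\Omega_x$ on $U$, for every $x\in\mathcal A$. At regular points it is the form (6). Together with Lemma 4.1, this proves (a).

By Fourier inversion, (b) follows if
$$\mathbb E\big[1_{\mathcal A}(x)\,\mathbf e(\Omega_x(\beta))\big]\ll\exp(-\ell^4)\tag{15}$$
for each nonzero $\beta\in\wedge^2U$.

Identify $M$ with $\mathbb F_3$ by choosing a generator $m_0$. Then $\beta\in\wedge^2\mathbb F_3^s$ has a nonzero entry $\beta_{ab}$. The indices $a,b$ are distinct, and neither is one of the $q_l$. Put $I=\{a,b,q_1,\dots,q_{t-2}\}$.

The vectors of $U$ with vanishing $a$-th coordinate form a hyperplane. We can therefore write
$$\beta=\sum_lu_l\wedge w_l,\qquad u_l,w_l\in U,\qquad w_{l,a}=0.$$
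Then $\beta_{ab}=\sum_lu_{l,a}w_{l,b}$. Lift $u_l$ to $\tilde u_l\in\Lambda$, regard each $w_{l,i}$ as an integer in $\{0,1,2\}$, and put
$$\theta^{(i)}=\sum_lw_{l,i}\,\tilde u_l\in H\qquad(1\le i\le s).$$
Let $\psi$ be a character of $B$ extending the character $\langle\,\cdot\,,m_0\rangle^{\pm1}$ of $M'$, with the sign of (9).

We now evaluate $\Omega_x(\beta)=\sum_l\Omega_x(u_l,w_l)$ using (8) and (9). By $(*)$, the terms at $S_0$ are constant on $\mathcal A$. By (7), we may choose each point $P_{x_i}$ to depend only on the type and on $i$. Then $(\rho_x(\sigma_{x_i})-1)P_{x_i}\in B$ is constant on $\mathcal A$ as well, by item 1. Hence there is a constant $\upsilon$ of modulus 1 such that
$$\mathbf e(\Omega_x(\beta))=\upsilon\prod_{i=1}^s\psi\big(c_x^{\theta^{(i)}}(\sigma_{x_i})\big)\qquad(x\in\mathcal A).$$

There are three kinds of factors in this product.

- For $i\in I\setminus\{b\}$ we have $\theta^{(i)}=0$, so the factor is 1.
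- The factors with $i\notin I$ multiply to the restriction to $\mathcal A$ of
$$\alpha(x)=\prod_{i\notin I}\psi\big(C_x^{\theta^{(i)}}(\mathbf s_{x_i})\big).$$
The words $\mathbf s_{x_i}$ here do not change when the coordinates in $I$ vary. So $\Delta_I\alpha=1$ by Lemma 5.2(a).
- For $i=b$, the type $\theta=\theta^{(b)}$ satisfies $\bar\theta_a=\beta_{ab}\ne0$ and $\bar\theta_{q_1}=0$. By (14), it satisfies the hypothesis of Theorem 5.3.

Expand $1_{\mathcal A}$ by Lemma 6.1 and apply Theorem 5.3 to each term. The left side of (15) is then at most $\exp(O(\ell^3)-\ell^5/2^{t+1})$ in absolute value. This proves (15). ∎

## 7. Proofs of the main results

**Proof of Theorem A.** By Proposition 2.3, it suffices to prove the formula on each cell $\mathcal K$ of a good box, with a uniform error $o(1)$.

For $0\le j\le h$, let $\mathcal R_j$ be the set of regular $x\in\mathcal K$ such that $r_i(k(x))=n_i$ for $1\le i\le j$. For $j<h$, consider the atoms of level $j$ that meet $\mathcal R_j$. They consist of positive points of $\mathcal K$, and their regular points make up exactly $\mathcal R_j$. By Proposition 3.3, their remaining points have total measure $o(1)$.

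Sum Proposition 6.2(b) over these atoms and over the forms with kernel of dimension $n_{j+1}$. There are $\exp(O(\ell^2))$ terms, so the total error is $o(1)$. For $j\ge1$ this gives
$$\Pr(\mathcal R_{j+1})=\pi(n_{j+1}\mid n_j)\Pr(\mathcal R_j)+o(1).$$
For $j=0$, Lemmas 3.2 and 4.1 show that $\dim V_0\to\infty$ uniformly on regular points, and that $\dim V_0\equiv\nu\pmod2$. So we get
$$\Pr(\mathcal R_1)=2\pi(n_1)\Pr\big(x\in\mathcal R_0,\ \nu(k(x))\equiv n_1\ (2)\big)+o(1).$$

The same formulas hold for the points that are regular in the mirror box. By Cassels' formula $\nu(-27k)=-\nu(k)$, so passing to the mirror preserves both $E^\circ_k$ and the parity of $\nu$ at these points.

By Proposition 3.3, the two sets of regular points are disjoint and cover $\mathcal K$ up to measure $o(1)$. Add the two results and use Lemma 3.2. The proportion of $\mathcal K$ on which $r_j=n_j$ for all $j\le h$ is
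$$\pi(n_1)\prod_{j<h}\pi(n_{j+1}\mid n_j)+o(1).\qquad∎$$

**Proof of Corollary B.** The limit in Theorem A is the law of a Markov chain. This chain is nonincreasing, preserves parity, and starts at each parity with probability $1/2$. For $n\ge2$ we have $\pi(n\mid n)=3^{-n(n-1)/2}\le1/3$. So the chain is absorbed at 0 or at 1, each with probability $1/2$.

Thus the densities of $\{r_h=0\}$ and $\{r_h=1\}$ both tend to $1/2$ as $h\to\infty$. The Selmer corank is at most $r_h$, and it has the same parity because the Cassels–Tate pairing is alternating. Hence it equals $r_h$ whenever $r_h\le1$. This proves the assertion about coranks.

Part 1 follows because the rank is at most the corank. For part 2, the average of $|\mathrm{Sel}_2(E_{dn^2})|$ is 3 by [ABS], so the average of $2^{\mathrm{rank}}$ is bounded. By Cauchy–Schwarz, a set of density zero then contributes nothing to the average rank.

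For part 3, the curve $x^3+y^3=n$ has trivial torsion unless $n$ is a cube or twice a cube. Any other $n$ is therefore a sum of two rational cubes exactly when $E_{-432n^2}$ has positive rank. ∎

**Proof of Corollary C.** Apply the 3-converse to the two sets of density $1/2$ in Corollary B, and use the last paragraph of its proof. ∎
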